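# Soliton resolution for the radial Klein–Gordon equation in three dimensions with a generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Baire-generic smooth nonlinearity of cubic type, every bounded radial solution of the undamped equation $u_{tt}-\Delta u+u=f(u)$ in $\mathbb R^3$ is asymptotically, in the energy norm, a stationary solution plus a free wave. There is no restriction on the energy and no spectral hypothesis. The main step is a rigidity theorem: generically, nonradiating solutions are stationary. The same method gives global attraction to solitary waves for generic $\mathbf U(1)$-invariant Klein–Gordon equations on the line whose nonlinearity is distributed over an interval.

## 1. Results

Consider real radial solutions of
$$u_{tt}-\Delta u+u=f(u),\qquad \vec u=(u,u_t)\in\mathcal H=H^1_{\rm rad}(\mathbb R^3)\times L^2_{\rm rad}(\mathbb R^3).\tag{1}$$
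Let $S(t)$ be the free evolution ($f=0$). Let $\mathcal F$ be the Fréchet space of $f\in C^\infty(\mathbb R)$ with $f(0)=f'(0)=f''(0)=0$ and finite seminorms
$$\|f\|_K=\sup_u\frac{|f'(u)|}{1+u^2}+\|f\|_{C^K[-K,K]},\qquad K\in\mathbb N .$$
*Generic* means outside a meagre set. *Bounded* means bounded in the energy space.

**Theorem A (soliton resolution).** *For generic $f\in\mathcal F$ the following holds. For every solution of (1) that is bounded on $[0,\infty)$, there are a stationary solution $Q\in H^1_{\rm rad}$, possibly zero, and $\vec u_+\in\mathcal H$ such that*
$$\|\vec u(t)-(Q,0)-S(t)\vec u_+\|_{\mathcal H}\to0\qquad(t\to\infty).\tag{2}$$

Cazenave [Ca] proved that forward-global solutions are bounded when $f$ has at most cubic growth and $uf(u)\ge(2+\epsilon)\int_0^uf$ for some $\epsilon>0$. This holds in a neighbourhood of $u^3$ in $\mathcal F$. So **for generic $f$ near the focusing cubic, every radial solution either blows up in finite time or satisfies (2)**.

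Call a solution $U$ *nonradiating* if it is bounded on $\mathbb R$ and $S(-t)\vec U(t)\rightharpoonup0$ as $t\to\pm\infty$. This includes all solutions with precompact orbit, in particular finite-energy breathers and quasiperiodic solutions.

**Theorem B (rigidity).** *For generic $f\in\mathcal F$, every nonradiating solution of (1) is stationary.*

The third result concerns complex solutions, with no symmetry assumption, of
$$\psi_{tt}-\psi_{xx}+\psi=p(x,|\psi|^2)\psi,\qquad x\in\mathbb R,\tag{3}$$
where $p$ is smooth, real, and zero for $|x|\ge1$. Fix one such $p_0$. Let $\mathcal P$ be the set of all such $p$ with $p-p_0\in C_b^\infty$, with the $C_b^\infty$ topology.

**Theorem C (attraction to solitary waves).** *For generic $p\in\mathcal P$ and every solution of (3) bounded in $H^1\times L^2$ on $[0,\infty)$, every weak limit of translates $\psi(t_n+\cdot)$ with $t_n\to\infty$ is a solitary wave $\varphi(x)e^{-i\omega t}$, possibly zero.*

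These theorems do not decide any prescribed nonlinearity, such as $f=u^3$ itself.

### Previous results

Comech [Co] starts from the soliton resolution conjecture and its local consequence, that the weak attractor consists of solitary waves. Komech's conjecture asserts such attraction for generic equations; see [KKo]. For $\mathbf U(1)$-invariant Klein–Gordon fields it was proved for polynomial nonlinearities acting at finitely many points or through a mean field [KK1, KK2, Co], using the Titchmarsh convolution theorem.

For (1) with $f=u^3$, the dynamics is classified below the ground state energy [IMN] and slightly above it [NS]. At arbitrary energy, radial resolution was known after adding damping [BRS]. Radial resolution is also known for the scale-invariant energy-critical wave equation [DKM, JL].

For Schrödinger and Klein–Gordon type equations, Tao [Ta] and Soffer–Wu [SWu] split solutions into a free wave and a compact or weakly localized remainder, which is not identified; see [HJW] for a recent account. Generic nonexistence of breathers was known in perturbative regimes, such as small single-bump breathers on the line [GGSZ].

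To our knowledge, Theorem A is the first soliton resolution theorem at arbitrary energy for undamped, nonintegrable, translation-invariant Klein–Gordon equations that have solitons.

### Method

A nonstationary nonradiating solution has level curves tangent to light rays (§3). If such solutions existed for a nonmeagre set of $f$, one would also exist for an $f$ with a jump in a high derivative. The jump emits a singularity along each tangent ray, and a sign argument shows that these singularities cannot cancel (§4). This is the main new idea. It is analogous in spirit to "corners always scatter" [BPS].

In §§5–6 we upgrade weak convergence to (2). We use the nonlinear Fermi golden rule [Si, SW, BC], which we prove to hold generically at every stationary solution, and a refined profile as in [CM].

## 2. Nonradiating solutions

In §§2–4 we also allow $f\in C^6$, with $f(0)=0$ and $|f'(u)|\le Cu^2$.

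A *test wave* is a radial free solution $w$ with Schwartz data. It satisfies $|w|\le C_w\langle t\rangle^{-3/2}$. Put $\Omega_t(u,w)=\int(u_tw-uw_t)\,dx$. If $\|\vec u\|_{\mathcal H}\le N$, then
$$\Big|\frac d{dt}\Omega_t(u,w)\Big|=\Big|\int f(u)w\,dx\Big|\le C_wN^3\langle t\rangle^{-3/2}.\tag{4}$$
So a solution $U$ bounded by $N$ on $\mathbb R$ is nonradiating if and only if, for all test waves,
$$|\Omega_t(U,w)|\le C_w'N^3\langle t\rangle^{-1/2}.\tag{5}$$

The next lemma follows ideas of [KK1, Ta]. Convergence in it means weak convergence in $\mathcal H$ at each time.

**Lemma 1.** *(a) Let $f_n\to f$ locally uniformly, with $|f_n(u)|\le C|u|^3$. Uniformly bounded nonradiating solutions for $f_n$ have a subsequence converging to a nonradiating solution for $f$.*

*(b) If $u$ is bounded on $[0,\infty)$ and $t_n\to\infty$, a subsequence of $u_n=u(t_n+\cdot)$ converges to a nonradiating solution.*

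*Proof.* The time derivatives are bounded in $L^2\times H^{-1}$, so Arzelà–Ascoli gives a convergent subsequence. The limit solves (1), because $H^1_{\rm rad}\subset L^p$ is compact for $2<p<6$. In (a), the bound (5) passes to the limit.

In (b), (4) shows that $S(-t)\vec u(t)$ has a weak limit $\vec u_+$. The values of $\Omega_t(u_n,w)$ at $t=+\infty$ and at $t=-t_n$ are the pairings of $\vec w(0)$ with $S(t_n)\vec u_+$ and with $S(t_n)\vec u(0)$. Both tend to zero, since $S(t)\rightharpoonup0$. Integrating (4) from these two ends gives (5) for the limit. ∎

Until the end of §4, $x\in\mathbb R$ is the signed radius and $U$ is even in $x$. Put $v=xU$ and $g(u)=f(u)-u$. Then $v$ is odd and $v_{tt}-v_{xx}=xg(U)$. If $\|\vec U\|_{\mathcal H}\le N$, the one-dimensional Sobolev inequality gives
$$|v|\le C_0N\min(1,|x|^{1/2}),\qquad |v(t,x)-v(t',x)|\le C_0N|t-t'|^{1/2}.\tag{6}$$
Define
$$\phi(s,x)=U(s+x,x),\qquad q(s,x)=(v_t-v_x)(s+x,x).$$
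Each line $\{s\}\times\mathbb R$ is a light ray. The definitions, the equation and the oddness of $v$ give
$$q=x(2\phi_s-\phi_x)-\phi,\qquad q_x=xg(\phi),\qquad x\phi_x+\phi=-q(s+2x,-x).\tag{7}$$

**Lemma 2.** *Let $U$ be nonradiating and bounded by $N$, and let $R\ge1$, $j\ge3$. Suppose that $f\in W^{j,\infty}_{\rm loc}$ and that $f$ is $C^{j+2}$ on $\{|u|\le C_0N/R\}$. Then $q(\cdot,\pm R)\in C_b^{j+1}$, and on the strip $|x|\le R$,*
$$x\phi\in W^{j+1,\infty},\qquad \phi,\ q,\ q_x\in W^{j,\infty}.$$
*The bounds depend only on $N,R,j$, the growth constant of $f$, and the indicated local norms of $f$. In particular, $U$ is smooth if $f$ is.*

*Proof. Exterior.* Put $F=xf(U)$, which is $O(x^{-2})$ for $x\ge1$, and $\gamma(\tau)=\sqrt{\tau^2-1}$. We claim that for $\chi\in C_c^\infty(\{|\tau|>1\})$ and $r\ge1$,
$$\chi(D_t)v(\cdot,r)=-\int_r^\infty\frac{\sin((y-r)\gamma(D_t))}{\gamma(D_t)}\,\chi(D_t)F(\cdot,y)\,dy.\tag{8}$$
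The function
$$W(t,y)=\int e^{i\tau(t_0-t)}\chi(\tau)\frac{\sin((y-r)\gamma(\tau))}{\gamma(\tau)}\,\frac{d\tau}{2\pi}$$
is a one-dimensional free wave that vanishes at $y=r$. Hence
$$\frac d{dt}\int_r^\infty(v_tW-vW_t)\,dy=\int_r^\infty FW\,dy+v(t,r)W_y(t,r).$$
Split $W=W^++W^-$ by the sign of the group velocity, which is bounded away from zero. By nonstationary phase, as $t\to\pm\infty$, the function $1_{y>r}W$ differs from $W^\pm(t,y)-W^\pm(t,-y)$ by $o(1)$ in $L^2(0,\infty)$. The same holds for the time derivatives. This odd wave is $y$ times a complex test wave, so the pairing tends to zero at both ends.

Integrating in $t$ proves (8). The integrals converge absolutely, because $\|\hat m\|_1\lesssim\|m\|_2^{1/2}\|m'\|_2^{1/2}$ gives $\|W(\cdot,y)\|_1\lesssim\langle y\rangle^{1/2}$.

Let $P_\lambda$, $\lambda\ge4$, be Littlewood–Paley projections in $t$. Apply the same kernel estimate after removing the translations $e^{\pm i(y-r)\tau}$ and rescaling $\tau$ by $\lambda$. From (8) and its $r$-derivative we get
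$$\lambda\|P_\lambda v(\cdot,r)\|_\infty+\|P_\lambda v_x(\cdot,r)\|_\infty\lesssim\int_r^\infty y^{1/2}\|P_\lambda F(\cdot,y)\|_\infty\,dy.\tag{9}$$
The low-frequency parts of $v$ and of $v_{xx}=v_{tt}+v-F$ are bounded, hence so is that of $v_x$.

For $y\ge R$, the map $v\mapsto yf(v/y)$ has $C^{j+2}$ norm $O(y^{-2})$ on $|v|\le C_0N$. Suppose $v$ is bounded in $C_t^{i-1/2}$ for $y\ge R$, where $1\le i\le j+2$. Then $\|F(\cdot,y)\|_{C^{i-1/2}}\lesssim y^{-2}$, and (9) bounds $v$ in $C_t^{i+1/2}$ and $v_x$ in $C_t^{i-1/2}$. Starting from (6), we obtain the assertion on $q(\cdot,\pm R)$.

*Interior.* We have $q(s,x)=q(s,-R)+\int_{-R}^xyg(\phi)\,dy$. By (6) the integrand is $O(|y|^{-1/2})$. So $q$ is bounded, and by oddness $v\in W^{1,\infty}$.

Suppose $v\in W^{i,\infty}$ with $1\le i\le j$. Then $U=\int_0^1v_x(t,\sigma x)\,d\sigma\in W^{i-1,\infty}$, and for $\partial\in\{\partial_t,\partial_x\}$,
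$$\partial(xg(U))=g'(U)(\partial v-U\partial x)+g(U)\partial x\in W^{i-1,\infty}.$$
Thus $q_x,q\in W^{i,\infty}$, and so $v\in W^{i+1,\infty}$. ∎

## 3. Light rays tangent to level curves

Fix a nonradiating $U$ and a level $a\ne0$. A *tangency* at level $a$ is a point where $\phi=a$ and $\phi_x=0$. A set is *free* if it contains no tangency at level $a$.

A *contact* is a tangency with $\phi_s\ne0$ that has *order 2* ($\phi_{xx}\ne0$) or *order 3* ($\phi_{xx}=0\ne\phi_{xxx}$). Since $\phi_x=\phi_s$ on $x=0$, contacts have $x\ne0$.

A *pattern* at level $a$ is one of the following.

* **I.** A contact $(s,x)$ such that the opposite half-line $\{(s,y):xy\le0\}$ is free.
* **II.** Two contacts $(s,x_-)$ and $(s,x_+)$ with $x_-<0<x_+$, each satisfying one of:
  * (a) it has order 2, and the line $\{s+2x_\pm\}\times\mathbb R$ is free;
  * (b) it has order 2, and a contact at level $a$ is designated on that line;
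  * (c) it has order 3.

A pattern has at most four points. Its *type* records the alternatives, the orders and the signs of the $x$-coordinates. A *persistent pattern* over a nondegenerate compact interval $J\not\ni0$ is a family of patterns of one type, one for each $a\in J$, whose points are Lipschitz functions of $a$.

**Lemma 3.** *If $f\in\mathcal F$ and $U$ is nonradiating and not stationary, then $U$ has a persistent pattern over some interval with rational endpoints.*

*Proof. Tangencies exist.* The function $U(\cdot,0)$ is not constant. Otherwise $w=v_t$ would solve $w_{tt}-w_{xx}=g'(U)w$ with zero Cauchy data on $x=0$. It would then vanish, by uniqueness with $x$ as the evolution variable.

So the range of $U(\cdot,0)$ contains an open interval $J_0\not\ni0$. Suppose a level $a\in J_0$ had no tangency. Then $U_t+U_x\ne0$ on $\{U=a\}$, and by evenness $U_t-U_x\neq0$ there as well. On a component that meets $x=0$ we would have $|U_t|>|U_x|$. That component would be a graph $t=T(x)$ with $|T'|<1$, defined for all $x$. This contradicts $|U|\le C/|x|$.

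*Most tangencies are contacts.* By (7),
$$2\phi_s+2x\phi_{sx}-2\phi_x-x\phi_{xx}=xg(\phi).\tag{10}$$
Suppose $\phi_x$ vanishes at a point together with all its derivatives of order at most two. The $x$-derivative of (10) gives $g(\phi)=0$ there, and then (10) gives $\phi_s=0$.

Now consider a point with $\phi_x=\phi_{xx}=\phi_{xxx}=0$ and $\phi_s\ne0$. Let $P$ be the first of $\phi_x,\phi_{xx},\phi_{sx}$ with $P_s\ne0$ at the point; one exists by the previous paragraph. Then $P=P_x=0$ there. So the point is critical for the restriction of $\phi$ to the smooth curve $\{P=0,\ P_s\ne0\}$.

By Sard's theorem, $\phi$ therefore maps the closed set $\{\nabla\phi=0\}\cup\{\phi_x=\phi_{xx}=\phi_{xxx}=0\}$ onto a $\sigma$-compact null set, which is meagre. At all other levels in $J_0$ every tangency is a contact, so a pattern exists.

*Persistence.* A contact of order $m$ lies on the curve $Z_m=\{\partial_x^{m-1}\phi=0,\ \partial_x^m\phi\ne0\}$, and $d(\phi|_{Z_m})\neq0$ there. The part of $Z_m$ where $d(\phi|_{Z_m})\ne0$ consists of countably many arcs, each smoothly parametrized by the level.

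By Baire's theorem, one type and one tuple of arcs serve for a set of levels that is dense in some open interval. Take a level of this set in that interval. Near it, the equalities defining the pattern hold by continuity. The remaining conditions are open; for freeness this follows from $|\phi|\le C/|x|$. ∎

## 4. Proof of Theorem B

**Lemma 4.** *Let $\varphi(s,y)$ be $C^2$, let $k$ be a positive odd integer, and put $\theta=1_{\{\varphi>0\}}\varphi_s^k$. Let $\alpha(s)<\beta(s)$ be Lipschitz, and put $E=[\alpha(s_0),\beta(s_0)]$.*

*(i) If $\varphi(s_0,\cdot)$ has only simple zeros in $E$, then $\int_E|\theta(s,y)-\theta(s',y)|\,dy\le C|s-s'|$ for $s,s'$ near $s_0$.*

*(ii) Let $w$ be Lipschitz with $w(s_0,\cdot)\ge0$ on $E$. Suppose that $\varphi=\varphi_y=0$, $\varphi_s\ne0$ and $w>0$ at a point $(s_0,y_0)$ with $y_0\in E$. Then $I(s)=\int_{\alpha(s)}^{\beta(s)}w\theta\,dy$ satisfies*
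$$I(s_0+\delta)-I(s_0-\delta)\ge c\sqrt\delta$$
*for some $c>0$ and all small $\delta>0$. In particular, a sum of such integrals cannot agree a.e. with a Lipschitz function near $s_0$.*

*Proof.* (i) The two indicator functions differ only where $|\varphi(s,y)|\le C|s-s'|$. This set has measure $O(|s-s'|)$.

(ii) Freezing $w,\alpha,\beta$ at $s_0$ costs $O(\delta)$. Put $D(y)=\theta(s_0+\delta,y)-\theta(s_0-\delta,y)$. We claim $D(y)\ge-C\delta$ for every $y$. This is clear if the indicator does not change. If it changes from 0 to 1, then $\varphi_s>0$ somewhere in between, so $\varphi_s(s_0+\delta,y)^k\ge-C\delta$. If it changes from 1 to 0, then $\varphi_s<0$ somewhere in between, so $\varphi_s(s_0-\delta,y)^k\le C\delta$, because $k$ is odd.

For $|y-y_0|\le c_1\sqrt\delta$ we have $|\varphi(s_0,y)|\le Cc_1^2\delta$. If $c_1$ is small, the indicator does change for these $y$, and $D(y)\ge\frac12|\varphi_s(s_0,y_0)|^k$. Integrating proves (ii). ∎

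**Proposition 5.** *Let $k\ge7$ be odd and let $a_0$ be an interior point of $J$. Let $f=f_0+h$, where $f_0\in\mathcal F$ and $h$ is compactly supported, zero near $0$, smooth away from $a_0$, and equal to $c(u-a_0)_+^k/k!$ near $a_0$, with $c>0$. Then no nonradiating solution for $f$ has a persistent pattern over $J$.*

*Proof.* Suppose one does, with bound $N$. Let $s_0$ be the coordinate $s$ in the definition of the pattern at level $a_0$. Choose $R\ge1$ with $C_0N/R<|a_0|/2$.

By Lemma 2, $q(\cdot,\pm R)$ is smooth. On $|x|\le R$ we have $x\phi\in C^{k,1}$ and $\phi,q,q_x\in C^{k-1,1}$. In particular, $\phi\in C^{k,1}$ away from $x=0$.

Write Lip for any Lipschitz function, and put $\theta=1_{\{\phi>a_0\}}\phi_s^k$. Then, almost everywhere,
$$\partial_s^kq_x=\partial_s^k(xg(\phi))=c\,x\,\theta+{\rm Lip}.\tag{11}$$
Indeed, $g^{(k)}-c1_{(a_0,\infty)}$ is locally Lipschitz. The term $g'(\phi)\partial_s^k(x\phi)$ is Lipschitz. All other terms of the chain rule contain at most $k-1$ derivatives of $g$ and of $\phi$.

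*Pattern I.* Integrating (11) over $[-R,R]$ shows that $\int_{-R}^Ry\theta\,dy$ agrees a.e. with a Lipschitz function. By Lemma 4(i), the integral over the free half-line is Lipschitz near $s_0$. The integral over the other half-line then contradicts Lemma 4(ii).

*Pattern II, Step 1: regularity of contact curves.* We show that near level $a_0$ each point of the pattern traces a graph $x=X(s)$ with
$$X\in C^{k-1,1},\qquad a(s):=\phi(s,X(s))\in C^{k,1},\qquad a'=\phi_s(s,X)\ne0 .$$
For order 2, the implicit function theorem applied to $\phi_x=0$ gives $X\in C^{k-1,1}$. Then $a'=\phi_s(s,X)\in C^{k-1,1}$.

For order 3, apply it to $\phi_{xx}=0$ to get $X\in C^{k-2,1}$. Differentiating $\phi_x(s,X)=0$ gives $\phi_{sx}=0$ on the curve. So $a''=\phi_{ss}(s,X)\in C^{k-2,1}$. Moreover, (10) becomes
$$2a'=Xg(a).\tag{12}$$
Hence $g(a)\ne0$ and $X\in C^{k-1,1}$.

*Step 2.* For the curves $X=X_\pm$ traced by $x_\pm$, we claim that
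$$(Xg(a)-2a')X'\in C^{k-1,1}.\tag{13}$$
In case (c) this expression vanishes by (12). In the other cases it suffices to show $X\in C^{k,1}$.

In case (b), let $a_*$ be the level function of the designated contact. Then $s+2X(s)=a_*^{-1}(a(s))$, which is $C^{k,1}$ by Step 1.

In case (a), (11) and Lemma 4(i) show that $\partial_s^kq$ is Lipschitz near the free line, within the strip. Since $q_x\in C^{k-1,1}$, we get $q\in C^{k,1}$ there. The last identity in (7) then gives $\phi_x\in C^{k,1}$ near the contact. The implicit function theorem gives $X\in C^{k,1}$.

*Step 3.* By (7), $q(s,X)=2Xa'-a$. Differentiating,
$$2a''=\frac{q_s(s,X)}X+\frac{a'+(Xg(a)-2a')X'}X .$$
The function $a(s)$ is the same for $X_-$ and $X_+$. So (13) implies
$$D(s):=\frac{q_s(s,X_-)}{X_-}-\frac{q_s(s,X_+)}{X_+}\in C^{k-1,1}.$$

On the other hand, write $q_s(s,X_\pm)=q_s(s,\pm R)+\int_{\pm R}^{X_\pm}\partial_sq_x\,dy$ and differentiate $D$ a total of $k-1$ times. Since $q_x$ and $X_\pm$ are $C^{k-1,1}$, every term is Lipschitz except those in which all derivatives fall on the integrand. By (11), almost everywhere,
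$$D^{(k-1)}(s)=c\int_{-R}^{X_-(s)}\frac y{X_-(s)}\,\theta\,dy+c\int_{X_+(s)}^R\frac y{X_+(s)}\,\theta\,dy+{\rm Lip}.$$
Both weights are positive, because $X_-<0<X_+$. Each interval has a contact at an endpoint when $s=s_0$. By Lemma 4(ii), $D^{(k-1)}$ is not Lipschitz near $s_0$. This is a contradiction. ∎

*Proof of Theorem B.* Say that a solution with a persistent pattern has *size at most $N$* if:

* $\|\vec U(t)\|_{\mathcal H}\le N$ for all $t$;
* the points of the pattern are bounded by $N$ and are $N$-Lipschitz in $a$;
* $|\phi_s|\ge1/N$ and $|\partial_x^m\phi|\ge1/N$ at its contacts of order $m$;
* $|\phi-a|+|\phi_x|\ge1/N$ on the sets required to be free.

Every persistent pattern has finite size, by compactness of $J$ and (6). Let $\mathcal B_{J,N}$ be the set of $f\in\mathcal F$ that have a nonradiating solution with a persistent pattern over $J$ of size at most $N$. By Lemma 3, it suffices to show that each $\mathcal B_{J,N}$ is nowhere dense.

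Suppose its closure contains $\{\|f-f_0\|_K<\epsilon\}$. Take an odd $k>\max(K,6)$ and $h$ as in Proposition 5 with $\|h\|_K<\epsilon$. Let $h_n$ be mollifications of $h$. For large $n$, choose $f_n\in\mathcal B_{J,N}$ with $\|f_n-f_0-h_n\|_n<1/n$. Then $f_n\to f_0+h$ in $C^6_{\rm loc}$, with a uniform growth bound.

Apply Lemma 1(a), and Lemma 2 with $j=4$. A subsequence of the corresponding solutions converges in $C^3_{\rm loc}$ to a nonradiating solution for $f_0+h$. Along a further subsequence the patterns have one type and their points converge uniformly. The defining equalities and the size bounds pass to the limit. So the limit has a persistent pattern over $J$, contradicting Proposition 5. ∎

## 5. Generic spectral properties

From here on $x\in\mathbb R^3$, $r=|x|$, and all functions are radial.

A nonzero stationary solution satisfies $Q''+\frac2rQ'+g(Q)=0$. It is Schwartz, its zeros are simple, and $re^rQ$ has a nonzero limit. The quantity $\frac12Q'^2+\int_0^Qg$ decreases strictly to zero. Hence $b=Q(0)$ is nonzero and is attained only at $r=0$. Also $Q''(0)=-g(b)/3\ne0$, since otherwise $Q\equiv b$. Thus
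$$Q-b\ \text{ has one sign, and }\ |Q-b|\asymp\min(r^2,1).\tag{14}$$

For any stationary $Q$, put $V_l=f^{(l)}(Q)$ and $L=-\Delta+1-V_1$. Multiplication by $r$ turns $L$ into a Dirichlet Schrödinger operator on the half-line, whose standard theory we use [CS]. It has finitely many simple eigenvalues below $1$, and absolutely continuous spectrum $[1,\infty)$.

Let $\omega_1^2,\dots,\omega_n^2$ be the eigenvalues in $(0,1)$, with $\omega_j>0$. Let $\psi_j$ be the normalized eigenfunctions with $\psi_j(0)>0$. They satisfy $r\psi_j\sim c_je^{-\kappa_jr}$, where $c_j\neq0$ and $\kappa_j=\sqrt{1-\omega_j^2}$. For $\tau\ge1$, let $\zeta_\tau$ solve $L\zeta_\tau=\tau^2\zeta_\tau$ with $\zeta_\tau(0)=1$. Consider the conditions:

* **(S1)** $\ker L=0$.
* **(S2)** $\Lambda:=\lim_{r\to\infty}(r\zeta_1)'\ne0$.
* **(S3)** $\ell\cdot\omega\notin\{0,1\}$ for all nonzero $\ell\in\mathbb Z^n$ with $\sum|\ell_j|\omega_j\le4$.

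Let $\mathcal M$ be the finite set of componentwise minimal elements of $\{m\in\mathbb N_0^n:m\cdot\omega>1\}$. Under (S3), each $m\in\mathcal M$ has $|m|\ge2$ and $m\cdot\omega<2$, and $m'\cdot\omega<1$ for $m'<m$. The numbers $m\cdot\omega$, $m\in\mathcal M$, are distinct.

Put $\varphi_{e_j}=\psi_j$. For $|m|\ge2$ with $m\cdot\omega<1$ or $m\in\mathcal M$, define $G_m$ recursively as the coefficient of $z^m$ in
$$\sum_{l\ge2}\frac{V_l}{l!}\Big(\sum_{0<m'<m}\varphi_{m'}z^{m'}\Big)^l .$$
When $m\cdot\omega<1$, set $\varphi_m=(L-(m\cdot\omega)^2)^{-1}G_m$. These are real Schwartz functions. The Fermi golden rule is:

* **(S4)** $\Gamma_m:=\int G_m\,\zeta_{m\cdot\omega}\,dx\ne0$ for all $m\in\mathcal M$.

**Proposition 6.** *For generic $f\in\mathcal F$, every stationary solution satisfies (S1)–(S4).*

*Proof.* The conditions hold for $Q=0$. Let $\mathcal K_N(f)$ be the set of nonzero stationary solutions with $\|Q\|_{H^1}\le N$. We show that the conditions hold on $\mathcal K_N(f)$ for all $f$ in an open dense set.

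*Step 1: (S1).* If $f_i\to f$ and $Q_i\in\mathcal K_N(f_i)$, a subsequence converges in $H^1$ to an element of $\mathcal K_N(f)$. This follows from compactness in $L^4$, the identity $Q_i=(1-\Delta)^{-1}f_i(Q_i)$, and the bound $\|Q_i\|_{H^1}^2\le C\|Q_i\|_{H^1}^4$. So (S1) on $\mathcal K_N(f)$ is an open condition on $f$.

If $\ker L\neq0$, it is spanned by one function $\psi$, and $\psi(0)\ne0$. By (14), a narrow nonnegative bump $h$ at $b$ has $\int h(Q)\psi\ne0$. By compactness, there are therefore $h_1,\dots,h_d$ such that the $C^1$ Fredholm map
$$(\epsilon,Q)\mapsto Q-(1-\Delta)^{-1}\Big(f+\sum\epsilon_ih_i\Big)(Q)$$
is a submersion near $\{0\}\times\mathcal K_N(f)$. Its zero set there is a $d$-dimensional manifold. By Sard's theorem, the projection of this manifold to $\epsilon\in\mathbb R^d$ has arbitrarily small regular values. At these values (S1) holds on $\mathcal K_N$.

*Step 2: dependence on $f$.* Near such an $f$, the set $\mathcal K_N$ is contained in finitely many nondegenerate branches $Q(f)$. It suffices to show that along one branch each remaining condition is open and dense, given the preceding ones.

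Let $\mathcal V=\langle x\rangle^{-3}L^2$. By the implicit function theorem in $\langle x\rangle^{-3}H^2$, the functions $V_1,V_2\in\mathcal V$ and $V_l\in\mathbb R\oplus\mathcal V$ ($l\ge3$) are continuous in $f$ and $C^1$ along lines $f+\epsilon h$. Their derivatives are
$$\dot V_l=h^{(l)}(Q)+V_{l+1}L^{-1}h(Q).\tag{15}$$

The numbers $\Lambda,\omega_j,\Gamma_m$ are $C^1$ functions of the $V_l$ in these spaces, for the following reasons.

* Simple eigenvalues, their eigenfunctions in $H^2$, and resolvents $L^2\to H^2$ depend smoothly on $V_1\in L^2$.
* The products defining $G_m$ are bounded multilinear maps into $L^2\cap\langle x\rangle^{-1}L^1$, since radial $H^2$ functions are $O(\langle x\rangle^{-1})$.
* The Volterra equation for $r\zeta_\tau$ shows that $\zeta_\tau\in\langle x\rangle L^\infty$ is $C^1$ in $(\tau,V_1)$ for $\tau>1$, and that $\Lambda=1-\int_0^\infty V_1r\zeta_1\,dr$ is $C^1$ in $V_1$.

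Under (S1) and (S2), $n$ is locally constant by Sturm oscillation theory. Under (S3), so is $\mathcal M$. Hence the conditions are open, and locally each follows from the nonvanishing of finitely many continuous functions. At a zero of such a function, we only need a direction $h$ in which its derivative is nonzero.

*Step 3: (S2) and (S3).* If $\Lambda=0$, then $r\zeta_1\to c\ne0$, and the Wronskian identity gives $c\dot\Lambda=-\int_0^\infty\dot V_1(r\zeta_1)^2dr$. Also $\ell\cdot\dot\omega=-\int\dot V_1\sum_j\ell_j\psi_j^2/(2\omega_j)\,dx$.

In both cases we must make $\int\dot V_1w\,dx\ne0$ for a smooth $w$ with $r^2w\sim c'e^{-2\kappa r}$, where $c'\ne0$ and $0\le\kappa<1$. Here we used that the $\kappa_j$ are distinct. By (15),
$$\int\dot V_1w=\int h'(Q)w+\int h(Q)y,\qquad y=L^{-1}(V_2w),$$
and $y=O(e^{-\sigma r})$ for every $\sigma<1$.

Assume $Q>0$ near infinity; the other sign is symmetric. Take $h(u)=\int_0^u\chi(t/\delta)\,dt$, where $\chi\in C_c^\infty((1,2))$ and $\int\chi(t)t^{2\kappa-1}dt\ne0$. If $\kappa>\frac12$, require also $\int\chi=0$.

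Define $r_\delta\to\infty$ by $Q(r_\delta)=\delta$. Then $e^{-r_\delta}\asymp\delta\log(1/\delta)$ and $Q(r_\delta+\rho)/\delta\to e^{-\rho}$. So the tail of $Q$ contributes
$$4\pi c'\Big(\int\chi(t)t^{2\kappa-1}dt+o(1)\Big)e^{-2\kappa r_\delta}\tag{16}$$
to $\int h'(Q)w$.

The neighbourhoods of the simple zeros of $Q$ contribute $O(\delta)$, and $\int h(Q)y=O(\delta)$. Thus (16) dominates if $\kappa\le\frac12$.

If $\kappa>\frac12$, then $h$ is supported in $[\delta,2\delta]$. The zeros now contribute $O(\delta^2)$, after an integration by parts, and $\int h(Q)y=O(\delta^{1+\sigma})$ for every $\sigma<1$. Since $2\kappa<2$, (16) again dominates.

*Step 4: (S4).* Let $M=|m|$. Take $h(u)=\delta^M\chi((u-b)/\delta)$, where $\chi\in C_c^\infty(\mathbb R)$, $\chi^{(M)}(0)>0$, and $\chi^{(M)}\ge0$ on the half-line containing the values of $Q-b$.

By (14), $h(Q)$ is supported in a ball of radius $O(\delta^{1/2})$. So $\|h^{(l)}(Q)\|_{\mathcal V}=O(\delta^{7/4})$ for $l<M$. The number $\Gamma_m$ depends only on $V_1,\dots,V_M$, and $V_M$ enters $G_m$ only through $V_M\prod_j\psi_j^{m_j}/m_j!$. By (15),
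$$\dot\Gamma_m=\int\chi^{(M)}\Big(\frac{Q-b}\delta\Big)\,\zeta_{m\cdot\omega}\prod_j\frac{\psi_j^{m_j}}{m_j!}\,dx+O(\delta^{7/4})\ge c\,\delta^{3/2}>0$$
for small $\delta$. ∎

## 6. Proof of Theorem A

Let $f$ satisfy the conclusions of Theorem B and Proposition 6, and let $u$ be bounded on $[0,\infty)$. By (S1) the stationary solutions are isolated in $H^1$, hence countable.

The weak $\omega$-limit set of $\vec u$ is a nonempty compact connected metric space. By Lemma 1(b) and Theorem B it consists of stationary solutions, so it is a single point. Thus
$$\eta(t):=\vec u(t)-(Q,0)\rightharpoonup0,\qquad\|\eta_1(t)\|_{L^4}\to0 .$$
Subscripts $1,2$ denote components. We have
$$\dot\eta=A\eta+(0,\mathcal N(\eta_1)),\qquad A=\begin{pmatrix}0&1\\-L&0\end{pmatrix},\qquad\mathcal N(\eta_1)=f(Q+\eta_1)-f(Q)-V_1\eta_1 .$$
Let $P_h,P_e,P_c$ be the spectral projections of $L$ onto $(-\infty,0)$, $(0,1)$ and $[1,\infty)$, acting on both components.

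### Linear estimates

Put $\mathcal W=\langle x\rangle^{-2}(H^2\times L^2)$. On a time interval $[T,T']$ define
$$\|\xi\|_{\mathcal X}=\|\xi_1\|_{L^{5/2}_tL^{20/3}_x}+\|\langle x\rangle^{-2}\xi_1\|_{L^2_{t,x}},\qquad\mathcal Y=L^1_t\mathcal H+L^2_t\mathcal W .$$

**Lemma 7.** *If $\xi=P_c\xi$ and $\dot\xi=A\xi+P_cF$, then, uniformly in the interval,*
$$\|\xi\|_{L^\infty\mathcal H}+\|\xi\|_{\mathcal X}\lesssim\|\xi(T)\|_{\mathcal H}+\|F\|_{\mathcal Y}.$$
*The same holds for the free equation.*

*Proof.* The Jost function of $L$ equals $\Lambda\neq0$ at the threshold, tends to 1 at infinity, and vanishes only at eigenvalues. So away from the eigenvalues, the half-line Green function of $L-\tau^2$ is $O(\langle\min(r,r')\rangle/\langle\tau\rangle)$; see [CS]. Therefore
$$\sup_{{\rm Im}\,\tau\ne0}\ \langle\tau\rangle\,\big\|\langle x\rangle^{-2}(L-\tau^2)^{-1}P_c\langle x\rangle^{-2}\big\|_{L^2\to L^2}<\infty .$$
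Let $B=\sqrt{LP_c}$. Stone's formula and Plancherel's theorem give the Kato smoothing bound $\|\langle x\rangle^{-2}e^{itB}P_cw\|_{L^2_{t,x}}\lesssim\|w\|_2$.

For $F\in L^2\mathcal W$, its dual, applied to $F_2$ and $LF_1$, gives the energy bound. The weighted bound with zero data follows from Plancherel's theorem and $\hat\xi_1=(L-\tau^2)^{-1}P_c(\hat F_2+i\tau\hat F_1)$. Sources in $L^1\mathcal H$ are handled by Minkowski's inequality.

Free waves with data in $\mathcal H$ lie in $L^2B^{1/6}_{6,2}\cap L^\infty H^1$ [NS, Lemma 2.46]. They therefore lie in $L^2L^8\cap L^\infty L^4\subset L^{5/2}L^{20/3}$. Since $5/2>2$, the Christ–Kiselev lemma [CK] extends the last bound to free solutions with sources in $\mathcal Y$. Finally, as in [RS], regard $\xi$ as a free solution with source $P_cF+(0,V_1\xi_1)\in\mathcal Y$. ∎

### The profile

For $z\in\mathbb C^n$ put $Z=\sum_{m\in\mathcal M}|z^m|$ and $\mathbf G(z)=\big(0,\sum_{m\in\mathcal M}(z^m+\bar z^m)G_m\big)$. Let $\Psi_j=(\psi_j,i\omega_j\psi_j)$. If $n=0$, all terms involving $z$ below are absent.

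**Lemma 8.** *There is a real polynomial $\Phi(z)=2\,{\rm Re}\sum z_j\Psi_j+O(|z|^2)$ in $z,\bar z$, with Schwartz coefficients, and there is a polynomial vector field*
$$\mathcal R_j(z)=z_j\big(i\omega_j+\varrho_j(|z_1|^2,\dots,|z_n|^2)\big),\qquad\varrho_j(0)=0,$$
*such that, for small $z$,*
$$A\Phi+(0,\mathcal N(\Phi_1))-D\Phi\,\mathcal R=\mathbf G(z)+O_{\mathcal W}(|z|Z).\tag{17}$$

*Proof.* Call a nonconstant monomial $z^\alpha\bar z^\beta$ *low* if $(\alpha+\beta)\cdot\omega<1$, or if $\alpha+\beta\in\mathcal M$ and $\alpha,\beta\ne0$. Its frequency $\nu=(\alpha-\beta)\cdot\omega$ then satisfies $|\nu|<1$. Every other nonconstant monomial is $z^m$ or $\bar z^m$ with $m\in\mathcal M$, or is $O(|z|Z)$.

Let $\Phi$ contain only low monomials. We cancel the low monomials on the left of (17) by induction on the degree. The coefficient of $z^\alpha\bar z^\beta$ is $(A-i\nu)\Phi_{\alpha\beta}$ plus known terms. When $\alpha-\beta=e_j$, it also contains a free multiple of $\Psi_j$, coming from $\varrho_j$.

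If $\alpha-\beta\ne\pm e_j$ for all $j$, then $A-i\nu$ is invertible on Schwartz pairs, by (S1) and (S3). If $\alpha-\beta=e_j$, then $i\nu$ is an algebraically simple eigenvalue with eigenvector $\Psi_j$, and we choose the free multiple to make the equation solvable. Conjugate monomials receive conjugate coefficients.

The terms involving $\varrho_j$ contain both $z$ and $\bar z$. So the first component of $\Phi_{m0}$ is $\varphi_m$, and the coefficient of $z^m$ for $m\in\mathcal M$ is $(0,G_m)$. Since $\mathcal M$ contains a multiple of each $e_j$, a Taylor remainder of high enough order is $O_{\mathcal W}(|z|Z)$. ∎

### The decay estimate

The map $z\mapsto P_e\Phi(z)$ is a local diffeomorphism, and $P_e\eta(t)\to0$. So for large $t$ we can write
$$\eta=\Phi(z)+\xi,\qquad P_e\xi=0 .$$
Here $z$ is $C^1$ and tends to $0$, $\xi$ is bounded in $\mathcal H$, and $\|\xi_1\|_{L^4}\to0$. With $d=\dot z-\mathcal R(z)$, (17) gives
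$$\dot\xi+D\Phi(z)d=A\xi+\mathbf G(z)+E,\qquad E=O_{\mathcal W}(|z|Z)+\big(0,\mathcal N(\Phi_1+\xi_1)-\mathcal N(\Phi_1)\big).\tag{18}$$

Fix a small $\epsilon>0$, and take $T$ so large that $|z|\le\epsilon$ for $t\ge T$. On $[T,T']$ put
$$\mathsf M=\|Z\|_{L^2}+\|\xi\|_{\mathcal X},\qquad\mathsf K=1+\epsilon\mathsf M+\epsilon\mathsf M^{5/2}.$$
By the free Strichartz estimate, $\mathsf M$ is finite and continuous in $T'$. It vanishes at $T'=T$. Below, implicit constants do not depend on $\epsilon,T,T'$.

*Errors.* Since $f''(0)=0$ and $f$ has at most cubic growth,
$$|\mathcal N(\Phi_1+\xi_1)-\mathcal N(\Phi_1)|\lesssim\langle x\rangle^{-4}(|z||\xi_1|+\xi_1^2)+|\xi_1|^3\lesssim\epsilon\langle x\rangle^{-4}|\xi_1|+\epsilon^{-1}|\xi_1|^3 .$$
We have $\|\xi_1^3\|_{L^2}\le\|\xi_1\|_{L^4}^{1/2}\|\xi_1\|_{L^{20/3}}^{5/2}$ and $\|\xi_1^3\|_{L^2}\lesssim1$. So the norm of $\epsilon^{-1}\xi_1^3$ in $L^1L^2\cap L^2L^2$ is at most $1+C_\epsilon\sup_{t\ge T}\|\xi_1\|_{L^4}^{1/2}\,\mathsf M^{5/2}$. After increasing $T$, depending on $\epsilon$, we get
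$$\|E\|_{\mathcal Y}+\|E\|_{L^2\mathcal H}\lesssim\mathsf K .$$

Applying $P_e$ to (18) gives $\|d\|_{L^2}\lesssim\|Z\|_{L^2}+\mathsf K$. Put $F=E-(D\Phi(z)-D\Phi(0))d$. Then
$$\dot\xi=A\xi+(1-P_e)(\mathbf G+F),\qquad\|F\|_{\mathcal Y}+\|F\|_{L^2\mathcal H}\lesssim\mathsf K .\tag{19}$$

*The field.* Lemma 7 controls $P_c\xi$. The finitely many coordinates of $P_h\xi$ are bounded and satisfy equations $\dot b=\lambda b+\sigma(t)$ with $\lambda$ real and nonzero. Integrating from $T$ or from $T'$, according to the sign of $\lambda$, gives $\|b\|_{L^2}\lesssim1+\|\sigma\|_{L^2}$. Thus
$$\|\xi\|_{\mathcal X}\lesssim\|Z\|_{L^2}+\mathsf K .\tag{20}$$

*The internal modes.* As in [KK1, Co], we use that only finite energy can be radiated. Since $\xi$ is bounded in $\mathcal H$, Duhamel's formula for (19) and Lemma 7 give
$$\Big\|\int_T^{T'}e^{-itB}P_c\sum_{m\in\mathcal M}(z^m+\bar z^m)G_m\,dt\Big\|_{L^2}\lesssim\mathsf K .$$
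The spectral transform of $B$ is $\tilde G(\tau)=c(\tau)\int G\zeta_\tau\,dx$, with $c$ continuous and positive on $(1,\infty)$. Writing $y_m(\tau)=\int_T^{T'}e^{-i\tau t}z^m\,dt$, we obtain
$$\Big\|\sum_{m\in\mathcal M}\big(y_m(\tau)+\overline{y_m(-\tau)}\big)\tilde G_m(\tau)\Big\|_{L^2(1,\infty)}\lesssim\mathsf K .\tag{21}$$

By (S3) and (S4), there are disjoint compact intervals $I_m\subset(1,\infty)$, centred at $m\cdot\omega$, on which $|\tilde G_m|\gtrsim1$. Since $|m|\ge2$,
$$|(\partial_t-im\cdot\omega)z^m|\lesssim\epsilon(Z+|d|),$$
and the right side has $L^2$ norm $O(\mathsf K)$. Integration by parts and Plancherel's theorem give $\|y_m\|_{L^2(\mathbb R\setminus I_m)}\lesssim\mathsf K$.

On $I_m$, every term of (21) other than $y_m\tilde G_m$ is therefore $O(\mathsf K)$ in $L^2$. Hence $\|y_m\|_{L^2(I_m)}\lesssim\mathsf K$ as well, and so $\|Z\|_{L^2}\lesssim\mathsf K$.

*Conclusion.* With (20), we have proved
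$$\mathsf M\le C_1(1+\epsilon\mathsf M+\epsilon\mathsf M^{5/2}).$$
For small $\epsilon$, continuity gives $\mathsf M\le2C_1$ for all $T'$.

So $P_c\xi$ solves the free equation with a source in $\mathcal Y([T,\infty))$. By the free case of Lemma 7, $S(-t)P_c\xi(t)$ converges in $\mathcal H$. Finally $\Phi(z)\to0$, and $P_h\xi\to0$ because $P_h$ has finite rank. This proves (2). ∎

## 7. Proof of Theorem C

*Limit trajectories.* Use as test waves the one-dimensional free waves whose data have Fourier transform in $C_c^\infty(\mathbb R\setminus\{0\})$. They decay rapidly in time on $[-1,1]$, so the proofs of Lemma 1(b) and (8) apply, with no odd reflection. The source vanishes for $|x|\ge1$.

Hence, as in [KK1], every limit $\Psi$ is a bounded solution on $\mathbb R$ such that $\Psi(\cdot,x)$ has spectrum in $[-1,1]$ for $|x|\ge1$. Call such solutions *confined*. This property is preserved under weak limits.

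By Bernstein's inequality and the equation, all time derivatives of $\Psi$ and $\Psi_x$ are bounded at $x=\pm1$. Integrating along both families of characteristics, as in Lemma 2, gives $\Psi\in W^{j+1,\infty}$ on $|x|\le1$ whenever $p\in W^{j,\infty}_{\rm loc}$, with uniform bounds.

*Generically, $|\Psi|$ is independent of $t$ on $|x|\le1$.* Put $\phi(s,x)=\Psi(s+x,x)$ and $\rho=|\phi|^2$. Suppose $\rho_s\ne0$ at a point with $|x|<1$. After a phase rotation, $\phi>0$ there. Choose a quadratic polynomial $\Theta(x)$ such that $\varphi=\rho-\Theta$ has a nondegenerate maximum in $x$, with value $0$, at that point.

On a suitable small rectangle $[s_1,s_2]\times[x_1,x_2]$ with $-1<x_1<x_2<1$, and for some $N$ that also bounds $\Psi$ in the energy space, we then have:

* ${\rm Re}\,\phi\ge1/N$ and $|\varphi_s|\ge1/N$;
* $\varphi\le-1/N$ for $x=x_1,x_2$;
* $\max_x\varphi(s,x)$ is at most $-1/N$ at one of $s_1,s_2$, and at least $1/N$ at the other.

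After increasing $N$, we may take the rectangle and the coefficients of $\Theta$ rational. The three conditions are closed under $C^1$ convergence. They force an interior point where $\varphi=\varphi_x=0$.

Fix these rational data and $N$. Suppose the set of $p$ admitting such a confined solution is somewhere dense. The limiting argument in the proof of Theorem B gives such a solution for
$$p=p_1+\chi(x)\chi_1(\rho)(\rho-\Theta(x))_+^k .$$
Here $p_1$ is smooth, $k$ is large and odd, $\chi\geq0$ is smooth, small and positive exactly on $(x_1,x_2)$, and $\chi_1$ is a cutoff equal to 1 on the range allowed by the bound $N$.

Put $q(s,x)=(\Psi_t-\Psi_x)(s+x,x)$, so that $q_x=(p-1)\phi$. Then, almost everywhere,
$${\rm Re}\,\partial_s^k\big(q(s,1)-q(s,-1)\big)=k!\int_{x_1}^{x_2}\chi\,({\rm Re}\,\phi)\,1_{\{\varphi>0\}}\varphi_s^k\,dx+{\rm Lip}.$$
The left side is smooth, which contradicts Lemma 4(ii). There are countably many choices of data, so the claim holds for generic $p$.

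*One frequency.* For such $p$, a confined $\Psi$ solves a linear equation with a time-independent potential. For $\chi\in C_c^\infty(\{|\tau|>1\})$, the function $\chi(D_t)\Psi$ solves the same equation and vanishes for $x\ge1$. By uniqueness with $x$ as the evolution variable, it vanishes everywhere.

So for $|x|\le1$, the function $\Psi(\cdot,x)$ is entire of exponential type, and $\Psi(t,x)\overline{\Psi(\bar t,x)}$ is constant in $t$. It is therefore zero or zero-free. Hadamard's theorem gives $\Psi=\varphi(x)e^{-i\omega(x)t}$ with $\omega(x)$ real.

If $\varphi\equiv0$ on $[-1,1]$, then $\Psi\equiv0$. Otherwise, on an interval where $\varphi\ne0$, the coefficient of $t^2$ in the equation gives $\omega'=0$. Then $\Psi_t+i\omega\Psi$ solves the linear equation and vanishes on a vertical strip, hence everywhere. ∎
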